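\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Q}{\mathcal{Q}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}
\title[Standing waves with a general potential]{Standing waves for nonlinear Schr\"odinger equations with a general potential: a necessary and sufficient condition for existence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bounded $C^1$ potentials $W$ on $\R^N$, $N\ge2$, for which the focusing subcritical equation
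\[
i\psi_t+\Delta\psi-W(x)\psi+|\psi|^{p-1}\psi=0
\]
has a nontrivial standing wave. There is none if $W$ is monotone and not invariant along some one-parameter group of rigid motions. We prove that this is the only obstruction: every other potential has standing waves at all large frequencies, and their number tends to infinity with the frequency. No critical point, symmetry or behavior at infinity is required. The result covers every $C^1$ almost periodic potential, as well as potentials without critical points. The solutions are sign-changing multi-bump solutions whose bumps lie along a rigid network of segments.
\end{abstract}
\maketitle

\section{Introduction}
The nonlinear Schr\"odinger equation
\[
i\psi_t+\Delta\psi-W(x)\psi+|\psi|^{p-1}\psi=0,\qquad (t,x)\in\R\times\R^N,
\]
describes an attractive condensate, or a self-focusing beam, in an external potential $W$. A standing wave of frequency $\lambda\in\R$ is a solution $\psi=e^{i\lambda t}\phi(x)$, where
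\begin{equation}\label{SW}
\Delta\phi-(\lambda+W(x))\phi+|\phi|^{p-1}\phi=0,\qquad \phi\in H^1(\R^N).
\end{equation}
Here $N\ge2$ and $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$. We ask for which potentials a nontrivial standing wave exists.

For $\lambda>0$, the function $v=\lambda^{-1/(p-1)}\phi$ solves the singularly perturbed problem
\begin{equation}\label{SPP}
\e^2\Delta v-V(x)v+f(v)=0\ \mbox{ in }\R^N,\qquad V=1+\delta W,
\end{equation}
with $\e^2=\delta=1/\lambda$ and $f(t)=|t|^{p-1}t$.

Many sufficient conditions for existence are known, and those for small $\e$ mostly start from a critical point of the potential. Floer and Weinstein \cite{FW} treated nondegenerate critical points. Potential wells were treated in \cite{R,DF1,BJ}, and topologically nontrivial critical sets in \cite{L,DF2,BT1}. Solutions with several bumps were found at local maxima and saddle points \cite{KW,BT2}, and at wells with nontrivial homology \cite{DLY,J}. In particular, Jin \cite{J} set out to find the essential condition on a well that produces multi-bump solutions. A second group of results starts from a stationary submanifold of a weighted volume \cite{AMN,DKW,MSY}. At a fixed frequency, the known results typically use periodicity \cite{CR} or a limit at infinity \cite{BL,WY,CPS,DWY}.

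In the opposite direction, the argument of Esteban and Lions \cite{EL} shows that there is no solution if $W$ is monotone and nonconstant in one direction. The same argument applies to screw motions. Let $\g$ be the Lie algebra of Killing fields $X(x)=Ax+b$, $A^T=-A$, and write $XW=X\cdot\nabla W$. We consider the following conditions:
\begin{enumerate}[(W1)]
\item $W\in C^1(\R^N,\R)$ and $W$ is bounded;
\item if $X\in\g$ and $XW\ge0$ in $\R^N$, then $XW\equiv0$.
\end{enumerate}
Our main result closes the gap between the sufficient conditions and this necessary one.

\begin{thm}\label{main}
Suppose that $N\ge2$, that $p>1$ is subcritical and that (W1) holds. Then the following are equivalent.
\begin{enumerate}[(i)]
\item For some $\lambda\in\R$, \eqref{SW} has a nonzero complex-valued solution.
\item For every $\ell\in\mathbb N$ and all $\lambda\ge\lambda_0(W,p,\ell)$, \eqref{SW} has $\ell$ nonzero real-valued solutions with distinct $L^2$ norms.
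\item $W$ satisfies (W2).
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
The conclusion (ii) holds for every Bohr almost periodic $W\in C^1(\R^N)$. It also holds for $W=\arctan\Xi_1(x)$, where $\Xi=(\Xi_1,\dots,\Xi_N)$ is any smooth diffeomorphism of $\R^N$ that equals the identity outside a compact set and satisfies $\nabla\Xi_1(0)=-e_1$.
\end{cor}

Almost periodic problems on the line were solved in \cite{STT}. In several variables an almost periodic function need not have a local minimum \cite{S}. The second potential in Corollary \ref{cor} has no critical point. It differs by a change of variables from $\arctan x_1$, which has no standing wave. Thus existence is not determined by the topology of the potential.

The construction allows a general nonlinearity, and it does not tie $\delta$ to $\e$. We assume:
\begin{enumerate}[(f1)]
\item $f\in C^1(\R)$ is odd, and $|f'(t)|\le C|t|^q$ for $|t|\le1$ and some $q\in(0,1]$;
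\item $\Delta U-U+f(U)=0$ has a positive, radial, strictly decreasing solution $U\in H^1\cap L^\infty$, and the kernel of $\Delta-1+f'(U)$ in $H^1(\R^N)$ is spanned by $\partial_1U,\dots,\partial_NU$.
\end{enumerate}
Both hold for subcritical powers \cite{K,CGNT}. We call a compactly supported measure $\mu$ \emph{balanced} if $\int XW\,d\mu=0$ for all $X\in\g$. This means that the potential exerts no total force and no total torque on $\mu$.

\begin{thm}\label{main2}
Suppose that $N\ge2$ and that (W1), (W2), (f1), (f2) hold. Then balanced probability measures exist. Let $\mu$ be one of them, let $\mathcal U$ be a weak neighborhood of $\mu$, and let $\ell\in\mathbb N$. There is $\e_0>0$ such that, for $0<\e\le\e_0$ and $|\delta|\le\e_0$, \eqref{SPP} has $\ell$ nonzero solutions $v\in H^1\cap L^\infty$ with distinct $L^2$ norms and with $v^2dx/\int v^2\in\mathcal U$.
\end{thm}

Our solutions change sign, and the number of their bumps is of order $1/\e$. We do not characterize the potentials that have positive solutions, nor those that have solutions at a prescribed frequency. To our knowledge, Theorem \ref{main} is the first necessary and sufficient condition for existence in a general class of potentials.

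We briefly describe the proof. Bumps of equal sign attract and bumps of opposite sign repel. A straight chain of bumps therefore acts as a cable or as a strut. From such chains we build a rigid body whose mass distribution is close to a given measure. It then suffices to find a mass distribution that has a nondegenerate equilibrium in the potential. Condition (W2) gives an equilibrium. Nondegeneracy follows from the boundedness of $W$, by the following Liouville lemma.

\begin{lem}\label{Liou}
Let $W$ be bounded and continuous, and let $X,Y\in\g$. If $X^2W+YW=0$ in the sense of distributions, then $XW=0$.
\end{lem}

The closest earlier work is that of Musso, Pacard and Wei \cite{MPW} and of Ao, Musso, Pacard and Wei \cite{AMPW}. Following Kapouleas \cite{Ka}, they placed signed bumps along planar networks to solve the autonomous equation. We take that idea from them, and the logarithmic quantity in Lemma \ref{frame} plays the role of their closability condition. Reductions that are uniform in the number of bumps go back to \cite{LNW}. We also use the stress forms of rigidity theory \cite{C} and Tutte's spring embedding \cite{T}. Lemma \ref{Liou} is an instance of the Choquet--Deny phenomenon \cite{A}, and we prove it directly.

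The paper is organized as follows. In Section \ref{s2}, we compute the forces between bumps. In Section \ref{s3}, we prove that (W2) is necessary and we find nondegenerate balanced measures. In Section \ref{s4}, we construct the network. In Section \ref{s5}, a fixed point argument completes the proofs of the theorems. The Appendix contains the proofs of Lemma \ref{Liou} and Corollary \ref{cor}.

\section{Preliminaries}\label{s2}
\subsection{Notation}
We write $B_R=\{|x|<R\}$ and $F(t)=\int_0^tf$. For $Z\in\g$, the rigid motion $e^Z$ is the time-one flow of $Z$. Let $\h=\{X\in\g\ |\ XW\equiv0\}$, and fix a linear complement $\m$ of $\h$ in $\g$. Weak convergence of measures is tested on bounded continuous functions. We identify a quadratic form with its symmetric matrix.

\subsection{Limit problem}
Let $G$ be the decaying fundamental solution of $-\Delta+1$, and let $I(r)$ be the spherical mean of $e^{x_1}$. For a bounded radial function $h=O(e^{-(1+q/2)r})$, variation of constants gives
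\[
G*h=G(r)\int_{B_r}hI+I(r)\int_{\R^N\setminus B_r}hG .
\]
Hence
\begin{equation}\label{rad}
G*h=\Big(\int he^{x_1}\Big)G+O(e^{-(1+q/2)r})\quad\mbox{as }r\to\infty,
\end{equation}
and this expansion may be differentiated once.

By comparison, $U$ lies between positive multiples of $e^{-(1\pm\eta)r}$ for every small $\eta>0$. Applying \eqref{rad} to $U=G*f(U)$, we find that $\gamma=\int f(U)e^{x_1}$ is positive and that $U\le Ce^{-r}$. Set
\[
\Psi(r)=-\gamma^2G'(r),\qquad \mathbf p(y)=\Psi(|y|)\frac y{|y|},\qquad k(r)=1-\frac{r\Psi'(r)}{\Psi(r)}.
\]
Applying \eqref{rad} to $h=f(U)*f(U)$, we obtain
\begin{equation}\label{pair}
\int f(U(x))\nabla U(x-y)\,dx=\mathbf p(y)+O(e^{-(1+q/2)|y|}).
\end{equation}
The expansions of Bessel functions give $\Psi(r)\sim cr^{-(N-1)/2}e^{-r}$ with $c>0$, and
\begin{equation}\label{Dp}
k(r)=r+\tfrac{N+1}2+O(r^{-1}),\qquad
D\mathbf p(r\nu)=\frac{\Psi(r)}r\big(\mathrm{Id}-k(r)\nu\otimes\nu\big),\qquad |D^2\mathbf p(r\nu)|\le C\Psi(r)
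\end{equation}
for $|\nu|=1$ and $r\ge1$.

\subsection{A projected problem}
Let $d$ be large. Take points $\xi_1,\dots,\xi_n$ with $|\xi_i-\xi_j|\ge d/2$ for $i\ne j$, signs $s_i=\pm1$, and a continuous function $P$ with $|P|\le e^{-d}$. Fix a nonzero radial function $0\le\chi\in C_c^\infty(B_1)$, and put
\[
U_i=s_iU(\cdot-\xi_i),\qquad \bar U=\sum_iU_i,\qquad \Theta_i=\chi(\cdot-\xi_i)\nabla U_i,\qquad r_i=|x-\xi_i|.
\]
Let $D_i=\{x\ |\ r_i\le r_j\mbox{ for all }j\}$. We look for $u=\bar U+\varphi$, with $\varphi$ vanishing at infinity, and for $c_i\in\R^N$ such that
\begin{equation}\label{proj}
-\Delta u+u+Pu-f(u)=\sum_ic_i\cdot\Theta_i,\qquad \int\varphi\,\Theta_i=0\quad(1\le i\le n).
\end{equation}
The constants in this section are independent of $n$, $d$, $\xi$ and $P$.

\begin{lem}\label{red}
Fix $\eta\in(0,\frac14)$. For large $d$, \eqref{proj} has a unique solution with $\|\varphi\|_\infty$ below a fixed small constant. It satisfies
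\begin{equation}\label{est}
\|\varphi\|_{C^1}+\max_i|c_i|\le Ce^{-d/4},\qquad |u|+|\nabla u|\le Ce^{-(1-\eta)r_i}\ \mbox{ in }D_i.
\end{equation}
It depends continuously on $\xi$, and on $P$ under locally uniform convergence.
\end{lem}
\begin{proof}
Consider first the linear problem
\[
-\Delta\varphi+\varphi-f'(\bar U)\varphi=h+\sum_i c_i\cdot\Theta_i,\qquad \int\varphi\,\Theta_i=0,
\]
for continuous functions vanishing at infinity. We claim that $\|\varphi\|_\infty+\max|c_i|\le C\|h\|_\infty$. Otherwise there is a sequence with $d\to\infty$, $\|h\|_\infty\to0$ and $\|\varphi\|_\infty+\max|c_i|=1$. Translate any one of the points $\xi_i$ to the origin. A subsequence converges to a bounded solution of
\[
-\Delta\varphi+\varphi-f'(U)\varphi=c\cdot\chi\nabla U,\qquad\int\varphi\,\chi\nabla U=0,
\]
which decays exponentially. Testing with $\nabla U$ gives $c=0$, and then (f2) gives $\varphi=0$. Thus $\max|c_i|\to0$. Since $f'(\bar U)$ is small away from the points $\xi_i$, also $f'(\bar U)\varphi\to0$ uniformly. The maximum principle gives $\|\varphi\|_\infty\to0$, a contradiction. By the Fredholm alternative, the linear problem is uniquely solvable.

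In $D_i$ we have $|f(\bar U)-\sum_j f(U_j)|\le C\sum_{j\ne i}|U_j|\le Ce^{-d/4}$. Since $f'$ is uniformly continuous on bounded sets, the contraction principle and elliptic estimates give existence, uniqueness and the first bound.

Outside balls of a fixed large radius around the $\xi_i$, we have $\Delta|u|\ge(1-\eta/2)|u|$. Comparison with $C\sum_je^{-(1-\eta/2)r_j}$ gives the second bound. Continuity follows from these bounds and uniqueness.
\end{proof}

\subsection{Forces between bumps}
We define the force on the $i$-th bump by
\[
\Phi_i=\int(c_i\cdot\Theta_i)\nabla u .
\]
By \eqref{est}, $\Phi_i=(m_0\mathrm{Id}+O(e^{-d/4}))c_i$, where $m_0=\frac1N\int\chi|\nabla U|^2>0$. Hence
\begin{equation}\label{cPhi}
|c_i|\le C|\Phi_i|.
\end{equation}
The exact antisymmetry in the next lemma prevents errors from accumulating along a long chain.

\begin{lem}\label{force}
Suppose that $P=P_1+P_2$ with $P_1\in C_c^1(\R^N)$ and $|P_1|\le|P|$. Then
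\[
\Phi_i=\sum_{j\ne i}\Phi_{ij}+E_i,\qquad E_i=\int_{D_i}\Big(P_2u\nabla u-\frac12u^2\nabla P_1\Big),
\]
where $\Phi_{ij}=-\Phi_{ji}$ and
\begin{equation}\label{Fij}
|\Phi_{ij}-s_is_j\mathbf p(\xi_j-\xi_i)|\le Ce^{-qd/16}e^{-(1-2\eta)|\xi_i-\xi_j|}.
\end{equation}
\end{lem}
\begin{proof}
Let $h_i=(-\Delta u+u)1_{D_i}$, so that $u=\sum_jG*h_j$. Since $\nabla G$ is odd, $\int h_i\,\nabla G*h_j$ is antisymmetric in $i$ and $j$. Multiply \eqref{proj} by $\nabla u$ and integrate over $D_i$. This gives the stated formula with
\[
\Phi_{ij}=\int h_i\,\nabla G*h_j-\int_{\partial D_i\cap\partial D_j}\Big(F(u)-\frac12P_1u^2\Big)\frac{\xi_j-\xi_i}{|\xi_j-\xi_i|}.
\]
On the common face, $r_i=r_j\ge|\xi_i-\xi_j|/2\ge d/4$. By (f1) and \eqref{est}, the last integral is bounded by the right side of \eqref{Fij}.

Next, we have
\[
|h_i-f(U_i)|\le Ce^{-qd/16}e^{-(1-\eta)r_i}\quad\mbox{in }\R^N.
\]
For $r_i\le d/8$ this follows from the first bound in \eqref{est}. For $r_i\ge d/8$ it follows from the second bound and (f1), by estimating each term separately. We may therefore replace $h_i,h_j$ by $f(U_i),f(U_j)$, with an error bounded by the right side of \eqref{Fij}. Since $G*f(U_j)=U_j$, the result follows from \eqref{pair}.
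\end{proof}

\section{Balanced measures}\label{s3}
\subsection{Necessity of (W2)}
\begin{prop}\label{nec}
If (W1) holds and \eqref{SW} has a nonzero solution, then (W2) holds.
\end{prop}
\begin{proof}
By elliptic regularity, $\phi$ is bounded and of class $C^2$. The symmetric tensor
\[
T=\Big(\frac12|\nabla\phi|^2+\frac12(\lambda+W)|\phi|^2-\frac{|\phi|^{p+1}}{p+1}\Big)\mathrm{Id}-\operatorname{Re}\nabla\phi\otimes\nabla\bar\phi
\]
is integrable, and $\operatorname{div}(TX)=\frac12|\phi|^2XW$ for $X\in\g$. Let $\chi_R$ be a standard cut-off function between $B_R$ and $B_{2R}$. Since $|X||\nabla\chi_R|\le C$,
\[
\frac12\int\chi_R|\phi|^2XW=-\int TX\cdot\nabla\chi_R\to0\quad\mbox{as }R\to\infty.
\]
If $XW\ge0$, then $\phi$ vanishes on the open set $\{XW>0\}$. Since $|\Delta\phi|\le C|\phi|$, unique continuation shows that this set is empty.
\end{proof}

\subsection{Nondegenerate balanced measures}
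For a compactly supported measure $\mu$ and $Z\in\m$, define $B_\mu(Z)\in\m^*$ by
\[
B_\mu(Z)(Y)=\int(YW)(e^Zx)\,d\mu(x).
\]
Then $\mu$ is balanced if and only if $B_\mu(0)=0$. If $\mu$ has a density $\rho\in C_c^\infty$, then $B_\rho$ is smooth. Its derivative at $0$ is the bilinear form
\[
H_\rho(Z,Y)=-\int(Z\rho)(YW),\qquad Z,Y\in\m.
\]
This form is symmetric when $\rho$ is balanced, because $H_\rho(Z,Y)-H_\rho(Y,Z)=\int\rho\,[Z,Y]W$.

\begin{prop}\label{bal}
Assume (W1) and (W2). Then balanced probability measures exist. Each of them is a weak limit of balanced probability densities $\rho\in C_c^\infty$ for which $H_\rho$ is nondegenerate on $\m$.
\end{prop}
\begin{proof}
The convex cone $\{B_\rho(0)\ |\ 0\le\rho\in C_c^\infty\}$ is all of $\m^*$. Otherwise it would lie in a closed half-space, and some $Y\in\m\setminus\{0\}$ would satisfy $YW\ge0$, contrary to (W2). Choose nonnegative densities that are mapped to plus and minus the elements of a basis of $\m^*$. By adding a nonnegative combination of them, with coefficients $O(|B_\rho(0)|)$, we can make any $\rho\in C_c^\infty$ balanced. This proves existence. Applied to mollifications, it shows that a balanced $\mu$ is approximated by balanced densities $0\le\rho_0\in C_c^\infty$.

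Let $\mathcal S$ be the vector space of the forms $H_\rho$, where $\rho\in C_c^\infty$ is balanced and may change sign. We claim that $\mathcal S$ contains a nondegenerate form. Take $H\in\mathcal S$ of maximal rank, and suppose that $0\ne X\in\ker H$. Let $\m_1$ be a complement of $\ker H$ in $\m$. For $H'\in\mathcal S$, the determinant of $H+tH'$ on $\m_1\oplus\R X$ is
\[
tH'(X,X)\det H|_{\m_1}+O(t^2).
\]
It vanishes by maximality of the rank, so $H'(X,X)=0$. Thus the distribution $X^2W$ annihilates every test function that is annihilated by all $YW$, $Y\in\m$. Since $\m$ has finite dimension, $X^2W+YW=0$ for some $Y\in\m$. Lemma \ref{Liou} gives $X\in\h$, a contradiction.

Write a balanced density with nondegenerate form as $\rho_1-\rho_2$, where $0\le\rho_1,\rho_2\in C_c^\infty$. Adding the same correction to both, we may assume that both are balanced. The polynomial $\det(H_{\rho_0}+t_1H_{\rho_1}+t_2H_{\rho_2})$ is not identically zero. It is therefore nonzero for some arbitrarily small $t_1,t_2>0$. We take $\rho$ to be $\rho_0+t_1\rho_1+t_2\rho_2$, normalized to have integral one.
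\end{proof}

\section{An initial network and its rigidity}\label{s4}
\subsection{Networks and stresses}
\begin{defn}
A \emph{network} $\Gamma$ is a finite connected graph whose vertices $a$ are distinct points $x_a\in\R^N$ and whose edges are straight segments. It is \emph{admissible} if edges meet only at common endpoints, and there at angles larger than $\pi/3$. An edge $e=ab$ has length $l_e$ and direction $\nu_e=\nu_{ab}=(x_b-x_a)/l_e$. A \emph{stress} is a family of nonzero numbers $\tau_e$, called tensions, such that $\sum_{b\sim a}\tau_{ab}\nu_{ab}=0$ at every vertex $a$.
\end{defn}
Admissibility is preserved by small displacements of the vertices. We denote by $|\Gamma|$ the total length, and by $\mu_\Gamma$ the length measure divided by $|\Gamma|$. Given a stress and a large $d$, define $d_e$ and $k_e$ by
\[
\Psi(d_e)=|\tau_e|\Psi(d),\qquad k_e=k(d_e).
\]
For fixed $\tau_e$, \eqref{Dp} gives
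\begin{equation}\label{ke}
k_e=k(d)-\log|\tau_e|+o(1)\quad\mbox{as }d\to\infty.
\end{equation}
For a displacement $z=(z_a)$ of the vertices, write $z_e=z_b-z_a$. The \emph{stiffness form} is
\[
K_d[z]=\sum_e\frac{\tau_e}{l_e}\big(|z_e|^2-k_e(\nu_e\cdot z_e)^2\big).
\]
Its kernel contains the space $\RR=\{(X(x_a))_a\ |\ X\in\g\}$ of infinitesimal rigid motions.

\begin{prop}\label{net}
Let $\mu$ be a compactly supported probability measure. There is $R>0$ such that $\mu$ is a weak limit of measures $\mu_\Gamma$, where $\Gamma\subset B_R$ is an admissible network that affinely spans $\R^N$ and has the following property. For every large $d$ there are a network $\Gamma_d$ with the same graph and a stress on $\Gamma_d$, such that $\Gamma_d\to\Gamma$ as $d\to\infty$ and
\begin{equation}\label{rigid}
C^{-1}d^{-3}\le|\tau_e|\le C,\qquad |z|\le Cd^3|K_dz|\quad\mbox{for }z\perp\RR.
\end{equation}
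Here $\RR$ and $K_d$ refer to $\Gamma_d$, and $C$ is independent of $d$.
\end{prop}

The network will consist of a rigid frame and a weakly stressed web that carries almost all of the length. We use the following fact, which is seen by taking a Schur complement:
\begin{itemize}
\item[($*$)] if $\Q_0,\Q_1$ are quadratic forms and $\Q_1$ is nondegenerate on $\ker\Q_0$, then $-k\Q_0+\Q_1+o(1)$ has a uniformly bounded inverse as $k\to\infty$.
\end{itemize}

\subsection{A rigid frame}
Let $o_0,\dots,o_N$ be the vertices of a regular simplex inscribed in the unit sphere. Join each pair by its shortest great arc. Divide each arc into $m$ equal parts of angle $\theta$, where $m$ is large and even. Then $m\theta<\pi$. Let $y_i$ be the resulting points, including the $o_l$. Let $\Sigma$ be the network of chords between consecutive points. The chords have length $h=2\sin(\theta/2)$.

At every $y_i$, the unit tangents of the outgoing arcs sum to zero. Hence
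\begin{equation}\label{sph}
\sum_{j\sim i}\nu_{ij}=-b_iy_i,\qquad b_i=\tfrac12h\deg(i),
\end{equation}
where $\deg(i)$ is $2$ or $N$. We take $m$ so large that $b_i<1$.

The \emph{frame} consists of $\Sigma$, $2\Sigma$ and the spokes $[y_i,2y_i]$, with tensions $-1$, $1$ and $-b_i$ respectively. This is a stress by \eqref{sph}. Two chords meet at an angle larger than $\pi/2$, and a chord meets a spoke at the angle $(\pi\pm\theta)/2$. Radial projection shows that there are no other intersections. So the frame is admissible.

\begin{lem}\label{frame}
For the frame, there is $c>0$ such that $|K_dz|\ge c|z|$ for all $z\perp\RR$ and all large $d$. This remains true after a dilation, and after finitely many new vertices are inserted in the edges.
\end{lem}
\begin{proof}
Put $k=k(d)$ and $w_{ij}=w_j-w_i$. Let $k_i=k-\log b_i+o(1)$ be the value of $k_e$ on the $i$-th spoke. Define
\[
K^\Sigma[w]=\frac1h\sum_{\rm chords}\big(|w_{ij}|^2-k(\nu_{ij}\cdot w_{ij})^2\big),\qquad
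S[w]=\sum_ib_i\big(|w_i|^2-k_i(y_i\cdot w_i)^2\big).
\]
Write the displacements of $\Sigma$ and $2\Sigma$ as $w+w^*$ and $2w+w^*$. Then
\[
K_d[z]=\tfrac12K^\Sigma[2w+w^*]-K^\Sigma[w+w^*]-S[w]=(K^\Sigma-S)[w]-\tfrac12K^\Sigma[w^*].
\]
The space $\RR$ corresponds to constant $w^*$ and to $w_i=Ay_i$ with $A^T=-A$. The form $\sum|w^*_{ij}|^2$ is positive definite modulo constants. By ($*$), $K^\Sigma$ has a bounded inverse modulo constants.

Next, $K^\Sigma-S=-k\Q_0+\Q_1+o(1)$, where
\begin{align*}
\Q_0[w]&=\frac1h\sum_{\rm chords}(\nu_{ij}\cdot w_{ij})^2-\sum_ib_i(y_i\cdot w_i)^2,\\
\Q_1[w]&=\frac1h\sum_{\rm chords}|w_{ij}|^2-\sum_ib_i|w_i|^2-\sum_ib_i\log b_i\,(y_i\cdot w_i)^2.
\end{align*}
The rotations $w_i=Ay_i$ lie in the kernels of all these forms. We show that $\Q_1$ is positive definite on $\ker\Q_0$ modulo rotations.

Let $w\in\ker\Q_0$, and put $\sigma_{ij}=\nu_{ij}\cdot w_{ij}/h$. Then
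\[
\sum_{j\sim i}\sigma_{ij}\nu_{ij}+b_i(y_i\cdot w_i)y_i=0\quad\mbox{for every }i.
\]
The only linear relation among the unit tangents at $y_i$ is that their sum vanishes. So the tangential part of this equation shows that all $\sigma_{ij}$ have a common value $t$. The radial part then gives $y_i\cdot w_i=t$. Thus $w=ty+\tilde w$, where
\[
y_i\cdot\tilde w_i=0,\qquad\nu_{ij}\cdot\tilde w_{ij}=0 .
\]
These relations imply that, on each arc, the component of $\tilde w$ along the arc is constant. Hence $\tilde w$ preserves all the products $o_l\cdot o_{l'}$ to first order. Any $N$ of the $o_l$ form a basis, so $\tilde w$ agrees with a rotation at $o_0,\dots,o_N$. Subtracting this rotation, we may assume that $\tilde w$ vanishes at these points. On each arc it is then orthogonal to the plane of the arc.

We have $\sum b_i=\sum_{\rm chords}h$, and $b_i=h$ at the interior points of the arcs. Therefore
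\[
\Q_1[ty+\tilde w]=-t^2\sum_ib_i\log b_i+\frac1h\sum_{\rm arcs}\Big(\sum_{j=0}^{m-1}|\tilde w_{j+1}-\tilde w_j|^2-h^2\sum_{j=1}^{m-1}|\tilde w_j|^2\Big),
\]
where $j$ numbers the points of an arc. The coefficient of $t^2$ is positive. The first Dirichlet eigenvalue of a path with $m$ edges is $4\sin^2\frac\pi{2m}$, and this exceeds $h^2$ because $m\theta<\pi$. So $\Q_1$ is positive definite as claimed, and ($*$) gives the first assertion.

A dilation multiplies $K_d$ by a constant. Suppose that a new vertex divides an edge $e$ into parts of lengths $l'$ and $l''$, both with tension $\tau_e$. Write its displacement as the linear interpolation of the endpoint displacements, plus $z'$. The new form is the old one plus
\[
\tau_e\Big(\frac1{l'}+\frac1{l''}\Big)\big(|z'|^2-k_e(\nu_e\cdot z')^2\big),
\]
and this block has a bounded inverse.
\end{proof}

\subsection{A web with prescribed length distribution}
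Let $\operatorname{supp}\mu\subset B_{R_0}$. Dilate the frame by a factor $R_1$ that is large compared with $R_0/\theta$, and put $R=3R_1$. It suffices to approximate measures $\sum_{j=1}^J\mu_j\delta_{p_j}$ with $\mu_j>0$ and $p_j\in B_{R_0}$. We may perturb the $p_j$. We first place two nearly parallel segments, called \emph{rails}, near each $p_j$. The points where new edges end on the frame are called \emph{anchors}.

\emph{The case $N=2$.} Here $R_1\Sigma$ is a regular polygon with $3m$ sides. Two opposite sides are perpendicular to a unit vector $o$. The rails are the chords in the direction $o$ through $p_j$ and through a nearby point $p_j'\in p_j+o^\perp$. They end on these two sides. For generic $p_j$ and sufficiently close $p'_j$, they are pairwise disjoint, and no other rail lies between the two rails of $p_j$. We give them tension $1$.

\emph{The case $N\ge3$.} Put $o=o_0$. For each $l$, choose one chord of $R_1\Sigma$ that starts at $R_1o_l$. A \emph{star} consists of $N+1$ segments that join a center $p\in B_{R_0}$ to anchors in the middle thirds of these chords. Its directions are $o_l+O(\theta)$. Hence, for small $\theta$, it has angles larger than $\pi/2$, and it carries positive tensions that are in equilibrium at $p$. It meets the frame only at its anchors, at almost right angles. Indeed, this holds for $p=0$, and it persists when $R_0/R_1$ is small.

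Take two stars with center $p_j$ for each $j$, with all anchors distinct. A segment from a given anchor meets a given segment of another star only if its center lies in a certain two-dimensional plane through that anchor. So, for generic $p_j$, stars with different indices $j$ are disjoint. Now move the center of the second star to a generic nearby point $p'_j$ of the hyperplane $p_j+o^\perp$. This hyperplane contains no anchor, so it meets each of the exceptional planes in at most a line. All the stars are then disjoint, and $[p_j,p_j']$ meets no star with another index. The rails are the two edges with directions close to $o$. They are the only edges of the two stars that enter the half-space $\{(x-p_j)\cdot o>0\}$.

In both cases, join the two rails by \emph{rungs} lying in distinct hyperplanes $\{(x-p_j)\cdot o=s\}$, with $s_0\le s\le2s_0$. If $s_0$ is small, the rungs are close to $p_j$. They meet the rails at almost right angles, and they meet no other edge. Their number is arbitrary. We choose it so that the total rung length $L_j$ near $p_j$ is large and $L_j/\sum_iL_i$ is close to $\mu_j$. The union of the frame and the new edges is an admissible network. Its normalized length measure is as close as we wish to $\sum\mu_j\delta_{p_j}$.

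The new edges form the \emph{web}. Its vertices other than the anchors are called \emph{free}. We now put the rungs under tension. Set $\omega_e=\tau_e/l_e>0$ on the pieces of the rails and stars, and $\omega_e=\omega$ on the rungs. Keeping the anchors fixed, determine the free vertices by
\begin{equation}\label{web}
\sum_{b\sim a}\omega_{ab}(x_b-x_a)=0\quad\mbox{for every free vertex }a.
\end{equation}
For $\omega\ge0$, every free vertex is joined to an anchor by edges of positive weight. So \eqref{web} has a unique solution, which is continuous in $\omega$. For $\omega=0$ it is the original configuration. We fix a small $\omega>0$. The resulting network $\Gamma$ is admissible, and $\mu_\Gamma$ is close to $\mu$.

\subsection{Proof of Proposition \ref{net}}
Regard the anchors as vertices of the frame. We mark the data of this frame with a superscript $0$. Fix $d_0$ for which Lemma \ref{frame} holds, and let $k_e^0$ be the corresponding numbers.

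Move the vertices of the frame to $x^0+z$, where $z\perp\RR^0$ is small. Place the free vertices at the solution of \eqref{web} for the new anchors. Assign the tensions
\[
\tau_e=\tau_e^0\frac{l_e}{l_e^0}\Big(1-k_e^0\Big(\frac{l_e}{l_e^0}-1\Big)\Big)\ \mbox{ on the frame},\qquad \tau_e=t\,\omega_el_e\ \mbox{ on the web}.
\]
The resultant $\sum_{b\sim a}\tau_{ab}\nu_{ab}$ vanishes at the free vertices. At the vertices of the frame it is a smooth function of $(z,t)$, equal to $-K_{d_0}^0z+O(|z|^2+|t|)$. By the implicit function theorem, there is $z=O(t)$ for which it equals $(Y(x_a^0))_a$ for some $Y\in\g$. Forces along edges do no work on a Killing field. Hence $\sum_aY(x_a^0)\cdot Y(x_a)=0$, where the sum is over the frame. For small $t$ this forces $Y=0$. So we have a stress. We take $t=d^{-3}$ and call the network $\Gamma_d$. The first part of \eqref{rigid} is clear.

Split a displacement into its frame part and its free part. Then
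\[
K_d=\begin{pmatrix}K_d^0+O(td)&tM_1\\ tM_1^T&tM_2\end{pmatrix},\qquad M_1=O(d).
\]
Define $d'$ by $\Psi(d')=t\Psi(d)$. By \eqref{ke}, $M_2=-k(d')\Q_0+\Q_1+o(1)$, where
\[
\Q_0=\sum_{\rm web}\omega_e(\nu_e\cdot z_e)^2,\qquad
\Q_1=\sum_{\rm web}\omega_e\big(|z_e|^2+\log(\omega_el_e)(\nu_e\cdot z_e)^2\big).
\]
These forms are computed on $\Gamma$, with $z=0$ at the anchors. On $\ker\Q_0$ all the numbers $\nu_e\cdot z_e$ vanish, so $\Q_1$ is positive definite there. By ($*$), $M_2^{-1}$ is bounded.

The Schur complement of the free block is therefore $K_d^0+O(td^2)=K_d^0+O(1/d)$. By Lemma \ref{frame}, all but $\dim\g$ of its eigenvalues are bounded away from zero. Its kernel contains the rigid motions of the displaced frame, so it consists exactly of these. Now let $K_dz=y$. Modulo $\RR$, the frame part of $z$ is $O(d|y|)$, and the free part is $O((t^{-1}+d^2)|y|)$. This proves \eqref{rigid}. \qed

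\section{Fixed point argument}\label{s5}
We assume the hypotheses of Theorem \ref{main2}. By Proposition \ref{bal}, choose a balanced probability density $\rho$ in the interior of $\mathcal U$ such that $H=H_\rho:\m\to\m^*$ is invertible. Choose $r_0>0$ so small that, for $Z\in\m$ with $|Z|\le r_0$, the image of $\rho$ under $e^Z$ lies in the interior of $\mathcal U$ and $|Z-H^{-1}B_\rho(Z)|\le r_0/4$. By Proposition \ref{net}, we can fix a network $\Gamma\subset B_R$ such that
\begin{equation}\label{choice}
|Z-H^{-1}B_{\mu_\Gamma}(Z)|\le r_0/2,\qquad (e^Z)_*\mu_\Gamma\in\operatorname{Int}\mathcal U\qquad\mbox{for }|Z|\le r_0.
\end{equation}
If $\m=\{0\}$, the variable $Z$ is simply omitted.

We next take $d$ large, and then $\e$ and $|\delta|$ small depending on $d$. The constants $C,\kappa,\sigma$ may depend on $\Gamma$, but not on $d,\e,\delta$. The constant in $O_d(\cdot)$ may depend on $d$. From now on $x_a,l_e,\nu_e,\tau_e$ and $\RR$ refer to $\Gamma_d$. By \eqref{rigid}, $d-C\le d_e\le d+C\log d$.

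\subsection{Configurations of bumps}
Divide each edge of $\e^{-1}\Gamma_d$ into $n_e$ equal \emph{links}, where $n_e$ is even and $|n_e-l_e/(\e d_e)|\le2$. Each link has length $d_e+O_d(\e)$. Let $\xi_1^0,\dots,\xi_n^0$ be the division points, including the vertices. Then $n\le C/(\e d)$. We write $i\sim j$ if $i$ and $j$ are the ends of a link, and $\varrho(i,j)$ for the least number of links that join them.

Let $s_i=1$ at the vertices and along the edges with $\tau_e>0$. Let the signs alternate along the edges with $\tau_e<0$; this is possible because $n_e$ is even. Thus $s_is_j=\operatorname{sign}\tau_e$ on every link of $e$.

We consider the points $\xi_i=\xi_i^0+\zeta_i$, where $\zeta$ belongs to the space
\[
\mathcal X=\{(\zeta_i)_{i=1}^n\ |\ (\zeta_a)_{a\ {\rm vertex}}\perp\RR\},\qquad\|\zeta\|=\max_{i\sim j}|\zeta_i-\zeta_j|.
\]
This is a norm, since $\sum_a\zeta_a=0$. Moreover $\e|\zeta_i|\le C\|\zeta\|/d$.

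For $\|\zeta\|\le1$ there is $\kappa\in(0,1)$ such that
\begin{equation}\label{geom}
|\xi_i-\xi_j|\ge\max\{1+\kappa,\ \kappa\varrho(i,j)\}\,d\qquad\mbox{if }\varrho(i,j)\ge2.
\end{equation}
Indeed, the intrinsic and Euclidean distances on $\Gamma_d$ are uniformly comparable, and $|\zeta_i-\zeta_j|\le\varrho(i,j)$. This gives the second lower bound. For the first, it remains to consider bounded $\varrho(i,j)$. The two points then lie on one edge, where the bound is clear, or on two edges that meet at an angle $\vartheta>\pi/3$. In the latter case, let them be $m_1,m_2\ge1$ links from the common vertex. Then
\[
|\xi_i-\xi_j|^2/d^2=m_1^2+m_2^2-2m_1m_2\cos\vartheta+o(1)\ge2-2\cos\vartheta+o(1),
\]
and $2-2\cos\vartheta>1$. This proves \eqref{geom}.

Fix $\eta=\min\{\kappa/8,q/128\}$. For $\|\zeta\|\le1$ and $|Z|\le r_0$, let $u$ be the solution in Lemma \ref{red} with
\[
P(x)=\delta W(e^Z(\e x)).
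\]
Let $\Phi=(\Phi_i)$ be the corresponding forces. They are continuous in $(\zeta,Z)$.

\subsection{An estimate of the forces}
A \emph{block} is either a single vertex, or a set of consecutive division points in the interior of one edge. For a family of vectors $J=(J_i)$, define
\[
\|J\|_*=\max\Big\{\Big|\sum_{i\in I}J_i\Big|\ \Big|\ I\mbox{ is a block}\Big\}.
\]
Let
\[
A_e=\frac{\tau_e}{d_e}(\mathrm{Id}-k_e\nu_e\otimes\nu_e),\qquad(\mathcal L\zeta)_i=\sum_{j\sim i}A_{e}(\zeta_j-\zeta_i),
\]
where $e$ is the edge that contains the link $ij$. We extend the elements of $\RR$ by zero to the division points that are not vertices.

\begin{lem}\label{rem}
There is $\sigma>0$ such that $J(\zeta,Z)=\Phi/\Psi(d)-\mathcal L\zeta$ satisfies
\[
\|J(\zeta,Z)\|_*\le C\|\zeta\|^2+Ce^{-\sigma d}+O_d(\e+|\delta|)
\]
for $\|\zeta\|\le1$ and $|Z|\le r_0$.
\end{lem}
\begin{proof}
Take $\psi_0\in C_c^\infty(\R^N)$ with $0\le\psi_0\le1$ and $\psi_0=1$ on $B_{R+2}$. Apply Lemma \ref{force} with $P_1=\psi_0(\e x)P$. We have $|\nabla P_1|\le C|\delta|\e$, and the support of $P_2$ is at distance at least $1/\e$ from the bumps. By \eqref{est},
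\[
\sum_i|E_i|\le C|\delta|n(\e+e^{-1/\e})\le C|\delta|.
\]

Let $I$ be a block. By antisymmetry, $\sum_{i\in I}\sum_{j\ne i}\Phi_{ij}$ equals the sum over $i\in I$ and $j\notin I$. At most $Cs^2$ of these pairs satisfy $\varrho(i,j)\le s$. By \eqref{Fij} and \eqref{geom}, the pairs with $\varrho(i,j)\ge2$ contribute at most
\[
C\sum_{s\ge2}s^2e^{-(1-2\eta)\max\{1+\kappa,\kappa s\}d}\le Ce^{-(1+\kappa/2)d}.
\]
A bounded number of links leave $I$. For each of them, \eqref{Fij} gives
\[
\Phi_{ij}=s_is_j\mathbf p(\xi_j-\xi_i)+O(e^{-(1+q/32)d}).
\]
Moreover, by \eqref{Dp},
\[
\frac{s_is_j\mathbf p(\xi_j-\xi_i)}{\Psi(d)}=\tau_e\nu_e+A_e(\zeta_j-\zeta_i)+O(\|\zeta\|^2)+O_d(\e),
\]
where $\nu_e$ points from $i$ to $j$. The terms $\tau_e\nu_e$ sum to zero, because $\tau$ is a stress. The linear terms sum to $\sum_{i\in I}(\mathcal L\zeta)_i$. The lemma follows with any $\sigma<\min\{\kappa/2,q/32\}$.
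\end{proof}

\begin{lem}\label{lin}
For every $J$ there is a unique $\zeta=\mathcal TJ\in\mathcal X$ with $\mathcal L\zeta+J\in\RR$. It satisfies $\|\mathcal TJ\|\le Cd^8\|J\|_*$.
\end{lem}
\begin{proof}
Number the division points of an edge $e=ab$ by $0,\dots,n_e$, and set $y_i=A_e(\zeta_i-\zeta_{i-1})$. The equations at the interior points read $y_{i+1}-y_i=-J_i$. They determine the interior displacements from $\zeta_a$ and $\zeta_b$. With $z_a=\e\zeta_a$, they give
\[
y_i=\frac{A_ez_e}{\e n_e}+O(\|J\|_*),
\]
where the last term is linear in $J$ and independent of $z$.

Since $\e n_ed_e=l_e+O_d(\e)$, the equations at the vertices become
\[
-(K_d+O_d(\e))z+O(\|J\|_*)\in\RR,\qquad z\perp\RR.
\]
By \eqref{rigid}, they have a unique solution, and $|z|\le Cd^3\|J\|_*$. Hence $|y_i|\le Cd^4\|J\|_*$. Finally, $|A_e^{-1}|\le Cd^4$.
\end{proof}

\subsection{The total force and torque}
Set $v(x)=u(\e^{-1}e^{-Z}x)$, and define $\beta(\zeta,Z)\in\m^*$ by
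\[
\beta(\zeta,Z)(Y)=-\int W\,Y(v^2)\Big/\int v^2 .
\]
By Lemma \ref{red}, $\beta$ is continuous.

In the following, limits are taken first as $\e,\delta\to0$ and then as $d\to\infty$. They are uniform for $\|\zeta\|\le1$ and $|Z|\le r_0$. By \eqref{est}, $\int_{D_i}u^2\to\int U^2$, and this mass stays near $\xi_i$. Also $\e dn_e$ tends to the length of the edge $e$ in $\Gamma$, and $\e\zeta_i\to0$. Therefore
\begin{equation}\label{mass}
\frac{v^2dx}{\int v^2}-(e^Z)_*\mu_\Gamma\to0\ \mbox{ weakly},\qquad \e^{1-N}d\int v^2\to|\Gamma|\int U^2.
\end{equation}
Outside the ball $e^ZB_{R+2}$, both $v$ and $\nabla v$ are exponentially small. Inserting the cut-off $\psi_0\circ e^{-Z}$ and integrating by parts, we get
\begin{equation}\label{beta}
\beta(\zeta,Z)-B_{\mu_\Gamma}(Z)\to0.
\end{equation}

\medskip
\noindent{\bf Completion of the proof of Theorem \ref{main2}.}
Consider the continuous map
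\[
(\zeta,Z)\mapsto\big(\mathcal TJ(\zeta,Z),\ Z-H^{-1}\beta(\zeta,Z)\big)
\]
on the compact convex set $\{\|\zeta\|\le e^{-\sigma d/2}\}\times\{|Z|\le r_0\}$. By Lemmas \ref{rem} and \ref{lin}, its first component has norm at most $Cd^8e^{-\sigma d}+O_d(\e+|\delta|)$. By \eqref{choice} and \eqref{beta}, its second component has norm at most $r_0$. So the map sends this set into itself, once $d$ is large and $\e,|\delta|$ are small. Brouwer's theorem gives a fixed point. At this point,
\[
\Phi/\Psi(d)\in\RR\qquad\mbox{and}\qquad\beta(\zeta,Z)=0.
\]
Thus $\Phi_a=\Psi(d)Y(x_a)$ at the vertices, for some $Y\in\g$. At all other points $\Phi_i=0$, and so $c_i=0$ by \eqref{cPhi}. It remains to prove that $Y=0$.

The integral $\int W\,X(v^2)$ vanishes for $X\in\m$, because $\beta=0$. It vanishes for $X\in\h$, because $XW\equiv0$. Changing variables, we obtain $\int P\,X(u^2)=0$ for every $X\in\g$. By the Euclidean invariance of the limit problem, also $\int(-\Delta u+u-f(u))Xu=0$. Testing \eqref{proj} with $Xu$ therefore gives
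\[
\sum_a\int(c_a\cdot\Theta_a)\,X\cdot\nabla u=0\qquad\mbox{for all }X\in\g.
\]
Take $X(x)=Y(\e x)$. On the support of $\Theta_a$ we have $X=Y(x_a)+o(1)|Y|$. By \eqref{cPhi},
\[
0=\Psi(d)\Big(\sum_a|Y(x_a)|^2+o(1)|Y|^2\Big).
\]
The vertices of $\Gamma$ affinely span $\R^N$, so $\sum_a|Y(x_a)|^2\ge c|Y|^2$ with $c>0$ independent of $d$. Hence $Y=0$, and all the $c_i$ vanish.

It follows that $v$ solves \eqref{SPP}. By \eqref{choice} and \eqref{mass}, $v^2dx/\int v^2\in\mathcal U$. Finally, perform the construction with $d=4^jd_1$ for $j=1,\dots,\ell$ and a large $d_1$, and take the smallest of the resulting bounds for $\e$ and $|\delta|$. By \eqref{mass}, the $\ell$ solutions have distinct $L^2$ norms. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Clearly (ii) implies (i). By Proposition \ref{nec}, (i) implies (iii). If (iii) holds, apply Theorem \ref{main2} with $f(t)=|t|^{p-1}t$ and $\e^2=\delta=1/\lambda$, and set $\phi=\lambda^{1/(p-1)}v$. This gives (ii). \qed

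\section{Appendix}
\noindent{\bf Proof of Lemma \ref{Liou}.}
The heat semigroup commutes with Killing fields, so we may assume that $W$ is smooth. We may also assume that $X\ne0$. Let $\mathfrak s\subset\g$ be the Lie algebra generated by $X$ and $Y$. Let $S$ be the corresponding connected Lie group of rigid motions. Fix $x\in\R^N$ and put $w(g)=W(gx)$. Then $w$ is a bounded solution of $(X^2+Y)w=0$ on $S$, where $X$ and $Y$ act as right-invariant vector fields. It suffices to show that $w$ is constant.

Let $\pi_t$ be the law at time $t$ of the diffusion with generator $X^2+Y$, started at the identity. Put $\pi=\int_0^\infty e^{-t}\pi_t\,dt$ and
\[
\Pi h(g)=\int h(\gamma g)\,d\pi(\gamma).
\]
By It\^o's formula, $\Pi w=w$. The measure $\pi$ is not concentrated at the identity. Away from the identity it solves the adjoint equation $(1-(X^2+Y)^*)\pi=0$. By H\"ormander's theorem \cite{H}, it has a smooth density there, since $X$ and $Y$ generate $\mathfrak s$. Hence $\pi$ dominates a positive multiple of right Haar measure on some nonempty open set $O$. Fix a nonempty open set $O'\Subset O$.

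For a bounded $h$ with $\Pi h=h$, define
\[
\omega_h(g)=\int|h(\gamma g)-h(g)|^2d\pi(\gamma)=\Pi(h^2)(g)-h(g)^2 .
\]
The series $\sum_n\Pi^n\omega_h$ telescopes and is bounded, so $\Pi^n\omega_h\to0$ pointwise.

Let $Z\in\mathfrak s$, and put $D(g)=w(ge^Z)-w(g)$. Then $\Pi D=D$. Suppose that for every $g$ there is $a_g\in S$ such that
\begin{equation}\label{ag}
O'a_g\subset O,\qquad w(\gamma ge^Z)=w(\gamma a_gg)\quad\mbox{for all }\gamma\in S.
\end{equation}
We write
\[
D(g)=\big(D(g)-D(\gamma g)\big)+\big(w(\gamma a_gg)-w(g)\big)-\big(w(\gamma g)-w(g)\big).
\]
Squaring and integrating over $\gamma\in O'$ gives $D^2\le C(\omega_D+\omega_w)$. By Jensen's inequality, $D^2\le\Pi^n(D^2)\to0$. Thus $D=0$.

Let $\mathfrak t$ be the ideal of constant vector fields in $\mathfrak s$. For $Z\in\mathfrak t$ we have $|\mathrm{Ad}_gZ|=|Z|$. So \eqref{ag} holds for small $Z\in\mathfrak t$, with $a_g=ge^Zg^{-1}$. Hence $w$ is invariant under the normal subgroup $\exp\mathfrak t$.

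For a general $Z\in\mathfrak s$, the linear part of $\mathrm{Ad}_gZ$ has the same norm as that of $Z$. An element of $\mathfrak s$ is determined modulo $\mathfrak t$ by its linear part. So $\mathrm{Ad}_gZ\in Z_g+\mathfrak t$, with $Z_g\in\mathfrak s$ and $|Z_g|\le C|Z|$. By the invariance just proved, \eqref{ag} holds for all small $Z\in\mathfrak s$, with $a_g=e^{Z_g}$. Since $S$ is connected, $w$ is constant. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
We check (W2). Let $X\in\g$ satisfy $XW\ge0$.

Suppose that $W$ is almost periodic. After a change of origin, $X=Ax+b$ with $Ab=0$, and then $e^{tX}x=e^{tA}x+tb$. The pairs $(e^{tA},W(\cdot+tb))$ form a one-parameter subgroup of the compact group $SO(N)\times\operatorname{Hull}(W)$. Hence there are $t_j\to\infty$ with $e^{t_jA}\to\mathrm{Id}$ and $W(\cdot+t_jb)\to W$ uniformly. So $W(e^{t_jX}x)\to W(x)$. The nondecreasing function $t\mapsto W(e^{tX}x)$ is therefore constant for $t\ge0$, and $XW(x)=0$.

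Suppose that $W=\arctan\Xi_1$. Outside a compact set, $XW=X_1/(1+x_1^2)$, where $X_1$ is the first component of $X$. So the affine function $X_1$ is a nonnegative constant. At the origin, $XW$ is a positive multiple of $-X_1$, so this constant is zero. Then $XW=X(W-\arctan x_1)$ is the divergence of a compactly supported field. It has integral zero, and hence it vanishes. \qed

\end{document}
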